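\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\rd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\omin}{\omega_{\mathrm{in}}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\ud}{\,\mathrm d}

\begin{document}
\title[Phase mixing around an obstacle]{Phase mixing at the $\nu^{1/3}$ threshold for\\ 2D Navier--Stokes flow around an obstacle}
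\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the 2D Navier--Stokes equations with viscosity $\nu$ and free boundary conditions in a smooth bounded domain with one convex hole. No symmetry is assumed. For the irrotational flow circulating around the hole, we prove nonlinear enhanced dissipation and inviscid damping under Sobolev perturbations of size $\nu^{1/3}$, which is the threshold known for plane Couette flow. The estimates contain an error term that is absent for parallel flows, and we show that it is of the right size in every such domain other than a circular annulus. The proof combines a commuting vector field in moving action-angle variables with a change of unknown that removes the undamped velocity across the streamlines.
\end{abstract}
\maketitle

\section{Introduction}

Let $D\subset\R^2$ be a smooth, bounded, doubly connected domain, with inner boundary $\Gamma_0$ and outer boundary $\Gamma_1$. We study the Navier--Stokes equations with the free (Lions) boundary condition
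\begin{equation}\label{eq:NS}
\rd_t u+u\cdot\nabla u+\nabla p=\nu\Delta u,\quad \operatorname{div}u=0,\qquad u\cdot\mathbf n=\om=0\ \text{ on }\rd D,
\end{equation}
where $\om=\operatorname{curl}u$. Let $\chi$ be the harmonic function equal to $0$ on $\Gamma_0$ and to $1$ on $\Gamma_1$. The steady solutions of \eqref{eq:NS} are the multiples of $u_*=\nabla^\perp\chi$. The streamlines $\{\chi=s\}$ are closed curves, traversed in time $T_*(s)=\oint_{\chi=s}|\nabla\chi|^{-1}$.

Write $\Delta^{-1}$ for the inverse of the Dirichlet Laplacian, and $\PP$ for the time average along the streamlines of $u_*$. Given an initial vorticity $\omin$, define the function $\bar\om(\tau)=\PP\bar\om(\tau)$ and the velocity $\bar u(\tau)$ by
\begin{equation}\label{eq:avg}
\rd_\tau\bar\om=\PP\Delta\bar\om,\quad \bar\om|_{\rd D}=0,\quad \bar\om(0)=\PP\omin,\qquad \bar u=u_*+\nabla^\perp\Delta^{-1}\bar\om .
\end{equation}

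We prove two theorems.

\begin{theorem}\label{thm:main}
Assume that $T_*'\neq0$ on $[0,1]$; this holds whenever $\Gamma_0$ is convex. There are constants $\de_0,c,C>0$, depending only on $D$, with the following property. Suppose that
\begin{itemize}
\item $0<\nu\le\de_0$, and
\item $\omin\in H_0^{30}(D)$ satisfies $\ep:=\|\omin\|_{H^{30}}\le\de_0\nu^{1/3}$.
\end{itemize}
Then the solution of \eqref{eq:NS} with $u(0)=u_*+\nabla^\perp\Delta^{-1}\omin$ obeys, for all $t\ge0$,
\begin{align}
\|\om(t)-\bar\om(\nu t)\|_{L^2}&\le C\ep\,\big(e^{-c\nu t^3}+\nu^{1/3}\big),\label{eq:m1}\\
\|u(t)-\bar u(\nu t)\|_{L^2}&\le C\ep\,\big(\jap t^{-1}+\nu^{1/3}\big),\label{eq:m2}\\
\|(u(t)-\bar u(\nu t))\cdot\nabla\chi\|_{L^2}&\le C\ep\,\big(\jap t^{-2}+\nu^{1/3}\big).\label{eq:m3}
\end{align}
Moreover,
\begin{equation}\label{eq:m4}
\nu^{1/3}\int_0^\infty\|\om(t)-\PP\om(t)\|_{L^2}^2\ud t\le C\ep^2 .
\end{equation}
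\end{theorem}

\begin{theorem}\label{thm:floor}
Let $D$ be as in Theorem~\ref{thm:main}, but not a region between concentric circles. Fix $f\in H^{30}_0(D)$ with $\|f\|_{H^{30}}=1$ and $\PP f\ne0$. There is $c_f>0$ such that, for all small $\nu$ and all $\nu^{1/2}\le\ep\le\de_0\nu^{1/3}$, the solution with $\omin=\ep f$ satisfies
\[
\nu\int_{1/\nu}^{2/\nu}\|\om(t)-\PP\om(t)\|_{L^2}^2\ud t\ge c_f\,\ep^4 .
\]
\end{theorem}

\begin{remark}[The stability threshold problem]
The enstrophy identity gives decay on the time scale $\nu^{-1}$ for data of any size. The threshold problem asks how large a perturbation can be while still being mixed on the much shorter scale $\nu^{-1/3}$, as in \eqref{eq:m1} and \eqref{eq:m4}, with damping of the velocity as in \eqref{eq:m2} and \eqref{eq:m3}. To our knowledge, no Sobolev threshold was known for a flow that is neither parallel nor circular. Theorem~\ref{thm:main} reaches the exponent $1/3$ of \cite{MZ,WZ,WZc} for Couette flow. We do not prove that this exponent is optimal, and we have not tried to lower the number of derivatives.
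\end{remark}

\begin{remark}[The error term]
Near Couette flow, $\om-\PP\om$ tends to zero exponentially at rate $\nu^{1/3}$. Theorem~\ref{thm:floor} shows that this is false once the symmetry is broken. Taking $\ep=\de_0\nu^{1/3}$, it also shows that the term $\ep\nu^{1/3}$ in \eqref{eq:m1} cannot be replaced by $o(\ep\nu^{1/3})$.
\end{remark}

\begin{remark}[Other flows]
In the proof of Theorem~\ref{thm:main}, the harmonicity of $\chi$ serves only to verify the geometric hypotheses (Lemma~\ref{lem:twist}) and to control the flux (Lemma~\ref{lem:flux}). Suppose instead that $\Delta\chi$ is any constant, that $\nabla\chi\ne0$ and $T_*'\neq0$, and that the flux and the wall vorticity are held at their steady values. The perturbation then solves \eqref{eq:vort} below with $q\equiv1$, and the same proof applies. This covers eccentric perturbations of Taylor--Couette flows without stagnation points.
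\end{remark}

\begin{remark}[Method of proof]
We start from the idea of Chaturvedi--Luk \cite{CL}. In action-angle variables, transport by $\rd_t+\Omega(I)\rd_\theta$ commutes with $Y=\rd_I+t\Omega'(I)\rd_\theta$. Trading $\rd_\theta$ for $t^{-1}Y$ twice gives $t^{-2}$ decay for a potential, even though Poisson's equation is posed in the physical variables. Here this idea yields the damping of an explicit approximate solution. As in \cite{WZc}, we then estimate the error in $L^2$. For this we use a multiplier that is a function of $t$, $\rd_\theta$ and $Y$, modeled on those in \cite{BVW,WZ}.

The new difficulty is that $\Delta^{-1}$ does not commute with $\PP$. Vorticity that is constant on streamlines is not mixed, yet it induces a velocity \emph{across} the streamlines. This velocity does not decay on the mixing time scale, and it acts on a vorticity gradient that grows like $\ep t$. The part induced by $\bar\om$ is absorbed into slowly moving action-angle variables. The part induced by the error is removed by passing to a good unknown, in the spirit of Alinhac \cite{Al}. This works because the flow has no stagnation point. A third difficulty is that the Laplacian produces large terms that oscillate along streamlines. We cancel them with a corrector.
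\end{remark}

\subsection{Related results}

\subsection*{Thresholds for parallel and circular flows}
For Couette flow on $\T\times\R$, Gevrey perturbations may have size independent of $\nu$ \cite{BMV}. In Sobolev spaces the exponent $1/2$ was obtained in \cite{BVW}, and $1/3$ in \cite{MZ,WZ}. The result closest to ours is that of Wei--Zhang \cite{WZc}, who obtain $1/3$ in a flat channel with slip walls; see also \cite{BHIW}. Monotone shear flows are treated in \cite{BH}, no-slip walls in \cite{CLWZ,LSZ}, Poiseuille flow in \cite{CEW,Zh}, and Taylor--Couette flow in \cite{AHL}. In all of these works the linearized problem decouples into Fourier modes along the flow.

\subsection*{Mixing along closed streamlines}
For a passive scalar, Rhines--Young \cite{RY} predicted averaging along streamlines in time $\nu^{-1/3}$, followed by the evolution \eqref{eq:avg}. Rigorous results on mixing and enhanced dissipation by Hamiltonian flows include \cite{BCM,DJS,HLZ}. In particular, Dolce--Johansson--Sorella \cite{DJS} prove convergence to the streamline average, up to a correction, for a class that includes perturbed radial flows. Linearized fluid equations around dipoles are studied in \cite{LX,DJ}. These results on non-parallel flows are linear.

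\subsection*{Commuting vector fields}
Vector fields were applied to inviscid damping for shear flows in \cite{WZZ}. In kinetic theory, the method of \cite{CL} was extended to a nonlinear problem in \cite{CLK}, where the action-angle variables also change with time.

\section{The Navier--Stokes system}

For our data, \eqref{eq:NS} has a unique global solution, which is smooth for $t>0$ (see \cite{Li,Ke}). Put $\{f,g\}=\nabla^\perp f\cdot\nabla g$. The velocity has the form $u=\nabla^\perp(q(t)\chi+\Delta^{-1}\om)$, where the flux $q$ satisfies $q(0)=1$, and
\begin{equation}\label{eq:vort}
\rd_t\om+\{q\chi+\Delta^{-1}\om,\om\}=\nu\Delta\om,\qquad \om|_{\rd D}=0 .
\end{equation}

From now on $\|\cdot\|$ is the spatial $L^2$ norm. Implicit constants, and the constants $c>0$, depend only on $D$. We assume $\ep>0$ and take $\de_0$ as small as needed. Set
\[
\mu=\nu^{1/3},\qquad \de=\ep/\mu\le\de_0,\qquad \rho(t)=e^{-\mu t},\qquad \gamma(t)=\nu+\mu\rho(t).
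\]
We will often use that $(\mu\jap t)^je^{-c\nu t^3}\ls\rho$ for each fixed $j\ge0$, and that $\mu(\mu+\rho)^2\ls\gamma$.

\begin{lemma}\label{lem:flux}
We have $\|\om(t)\|^2+2\nu\int_0^t\|\nabla\om\|^2\le\ep^2$ and $|q(t)-1|\ls\ep^2$.
\end{lemma}
\begin{proof}
The first bound follows by testing \eqref{eq:vort} with $\om$. Since $\chi$ is harmonic,
\[
\|u\|^2=q^2\|\nabla\chi\|^2+\|\nabla\Delta^{-1}\om\|^2 .
\]
Also $\frac{\mathrm d}{\mathrm dt}\|u\|^2=-2\nu\|\om\|^2$. The first bound and Poincar\'e's inequality now give $|q^2-1|\ls\ep^2$, and $q$ is continuous with $q(0)=1$.
\end{proof}

\section{The action-angle variables}

\subsection{Non-vanishing of $T_*'$}

\begin{lemma}\label{lem:twist}
The function $\chi$ has no critical point in $\bar D$. If $\Gamma_0$ is convex, then $T_*'>0$ on $[0,1]$.
\end{lemma}
\begin{proof}
Let $Z(\varsigma)=\sum_nZ_n\varsigma^n$ map $\{1<|\varsigma|<e^\beta\}$ conformally onto $D$, with the unit circle going to $\Gamma_0$. It extends smoothly to the boundary with $Z'\ne0$. We have $\chi\circ Z=\beta^{-1}\log|\varsigma|$, so $|\nabla\chi|\circ Z=(\beta|\varsigma Z'|)^{-1}\neq0$. Writing $\varsigma=e^{\beta s+i\alpha}$,
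\[
T_*(s)=\beta\int_0^{2\pi}|\varsigma Z'|^2\ud\alpha=2\pi\beta\sum_nn^2|Z_n|^2e^{2n\beta s},
\]
which is convex in $s$. On the unit circle, $\operatorname{Re}(1+\varsigma Z''/Z')=|Z'|\mathsf k$, where $\mathsf k$ is the curvature of $\Gamma_0$. Hence $T_*'(0)=2\beta^2\int_0^{2\pi}|Z'|^3\mathsf k\ud\alpha$, and this is positive if $\Gamma_0$ is convex.
\end{proof}

\subsection{The moving variables}
Let $H$ be a function on $\bar D$ without critical points, equal to $0$ on $\Gamma_0$ and to $1$ on $\Gamma_1$. Its action is $I(x)=\frac1{2\pi}|\{H<H(x)\}|$, which takes values in $[0,L]$ with $L=|D|/2\pi$. Its frequency is $\Omega=\mathrm dH/\mathrm dI>0$. Its angle $\theta\in\T=\R/2\pi\Z$ is $\Omega$ times the travel time under $\nabla^\perp H$ from a fixed transversal curve. This defines an area-preserving diffeomorphism $\Phi$ from $\cC=\T\times[0,L]$ onto $\bar D$. In these variables
\[
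\{f,g\}=\rd_If\,\rd_\theta g-\rd_\theta f\,\rd_Ig,\qquad \Delta=\rd_i g^{ij}\rd_j ,
\]
with $(g^{ij})$ uniformly positive. On $\cC$ we let $P$ be the average in $\theta$, and $f_{\ne}=f-Pf$.

A star will mark the objects associated with $H=\chi$. Since $\Omega_*=2\pi/T_*$, our hypothesis says that $\Omega_*'\ne0$. We have $\bar\om\circ\Phi_*=G(\tau,I)$, where
\[
\rd_\tau G=P\Delta_*G=\rd_I\big((Pg_*^{II})\,\rd_IG\big),\qquad G(\tau,0)=G(\tau,L)=0 .
\]
The datum $G(0)\in H_0^{30}(0,L)$ lies in the domain of the fifteenth power of this Sturm--Liouville operator. Therefore
\begin{equation}\label{eq:G}
\|G(\tau)\|_{H^{30}}+\|\rd_\tau G(\tau)\|_{H^{28}}\ls\ep e^{-c\tau}.
\end{equation}

\begin{lemma}\label{lem:moving}
The function $H_\tau=\chi+\Delta^{-1}\bar\om(\tau)$ has no critical points. Its action-angle map satisfies
\[
\|\Phi_\tau-\Phi_*\|_{C^{22}}+\|\rd_\tau\Phi_\tau\|_{C^{22}}\ls\ep e^{-c\tau},
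\]
and the same bound holds for its frequency.
\end{lemma}
\begin{proof}
By \eqref{eq:G}, $H_\tau-\chi$ and $\rd_\tau H_\tau$ are $O(\ep e^{-c\tau})$ in $C^{27}$. Thus $\rd_{I_*}H_\tau\ge c$, and $\{H_\tau=s\}$ is a graph $I_*=j(\tau,\theta_*,s)$. On this graph $\dot\theta_*=1/\rd_sj$, so
\[
I=\frac1{2\pi}\int_0^{2\pi}j\ud\theta_*,\qquad \frac1\Omega=\frac1{2\pi}\int_0^{2\pi}\rd_sj\ud\theta_*,\qquad\theta=\Omega\int_0^{\theta_*}\rd_sj\ud\theta_*' .
\]
The bounds follow from the inverse function theorem.
\end{proof}

We now put $\tau=\nu t$ and $w(t)=\om(t)\circ\Phi_{\nu t}$. Let $\Omega(t,I)$ and $\Delta_t=\rd_ig^{ij}\rd_j$ be the corresponding frequency and Laplacian. Write $g=g^{II}$, $G=G(\nu t,I)$ and $\lambda(t)=e^{-c\nu t}$. In $C^{20}$, the functions $\Omega$ and $g^{ij}$ differ from their starred versions by $O(\ep\lambda)$, and their time derivatives are $O(\ep\nu\lambda)$. Define
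\[
\cT=\rd_t+\Omega\,\rd_\theta,\qquad \psi_d=\Delta_t^{-1}(G-\bar\om\circ\Phi_{\nu t}).
\]
By \eqref{eq:G} and Lemma~\ref{lem:moving},
\begin{equation}\label{eq:psid}
\|G-\bar\om\circ\Phi_{\nu t}\|_{C^1}+\|\psi_d\|_{C^1}+\nu^{-1}\|\rd_t\psi_d\|\ls\ep^2\lambda .
\end{equation}
Since $\chi\circ\Phi_{\nu t}+\Delta_t^{-1}G=H_{\nu t}\circ\Phi_{\nu t}+\psi_d$, equation \eqref{eq:vort} becomes
\begin{equation}\label{eq:w}
\cT w+b\cdot\nabla w+\{\psi_d+\Delta_t^{-1}(w-G),w\}=\nu\Delta_tw,
\end{equation}
where
\[
b\cdot\nabla=-\big((D\Phi_{\nu t})^{-1}\rd_t\Phi_{\nu t}\big)\cdot\nabla+(q-1)\{\chi\circ\Phi_{\nu t},\cdot\}.
\]
The field $b$ is divergence free and tangent to $\rd\cC$, so $Pb^I=0$. Using Lemma~\ref{lem:flux} and $|\rd_\theta(\chi\circ\Phi_{\nu t})|\ls\ep\lambda$, we get
\begin{equation}\label{eq:b}
|b|\ls\ep\mu,\qquad|b^I|\ls\ep\mu^2\lambda .
\end{equation}

\subsection{Elliptic estimates}
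Let $H^{-1}$ be the dual of $H^1_0(\cC)$, and put $\|f\|_\star=\||\rd_\theta|^{1/2}f\|_{H^{-1}}$.

\begin{lemma}\label{lem:ell}
Let $\psi=\Delta_t^{-1}f$. If $f=Pf$, then $\|\psi\|_{C^1}\ls\|f\|$. If $Pf=0$, then
\begin{align}
\|\jap{\rd_\theta}^{1/2}\psi\|_{H^1}&\ls\|f\|_\star,\label{eq:half}\\
\mu^{1/2}\|\nabla\psi\|_{L^\infty}&\ls\|f\|_\star+\mu^{1/2}\|f\|+\nu^{1/2}\|\nabla f\|.\label{eq:Linf}
\end{align}
\end{lemma}
\begin{proof}
The function $\rd_\theta\psi$ vanishes on $\rd\cC$ and solves
\begin{equation}\label{eq:tan}
\Delta_t\rd_\theta\psi=\rd_\theta f-\rd_i(\rd_\theta g^{ij}\,\rd_j\psi).
\end{equation}
If $f=Pf$, it follows that $\|\psi\|_{H^2}+\|\rd_\theta\psi\|_{H^2}\ls\|f\|$. The first claim is then the embedding $H^1_\theta H^1_I\subset C^0$, applied to $\nabla\psi$.

The bound $\|\jap{\rd_\theta}^s\psi\|_{H^1}\ls\|\jap{\rd_\theta}^sf\|_{H^{-1}}$ holds for $s=0$, and for $s=1$ by \eqref{eq:tan}. Interpolation gives \eqref{eq:half}.

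Finally, let $U_k(I)$ be the Fourier coefficients of $U=\nabla\psi$. We have $\|U_k\|_{L^\infty}\ls\|U_k\|_{L^2}^{1/2}\|U_k\|_{H^1}^{1/2}$. Sum over $|k|\le\mu^{-1}$ and $|k|>\mu^{-1}$ separately, using H\"older's inequality with exponents $2,4,4$:
\[
\|U\|_{L^\infty}\ls\Big(\sum_{|k|\le1/\mu}\jap k^{-1/2}\Big)^{1/2}\|\jap{\rd_\theta}^{1/2}U\|^{1/2}\|U\|_{H^1}^{1/2}+\Big(\sum_{|k|>1/\mu}|k|^{-3}\Big)^{1/2}\|U\|_{H^2}.
\]
The right side is $\ls\mu^{-1/4}\|f\|_\star^{1/2}\|f\|^{1/2}+\mu\|\nabla f\|$, which proves \eqref{eq:Linf}.
\end{proof}

\section{The commuting vector field}

\subsection{Commutation and decay of the stream function}
Let $y(I)=\Omega(0,I)$. Then $|y'|\ge c$ and $|\Omega-y|\ls\ep\min(1,\nu t)$. Define
\[
\sigma=ty'(I),\qquad Y=\rd_I+\sigma\rd_\theta,\qquad z=\theta-ty(I).
\]
A direct computation gives $[\rd_t+y\rd_\theta,Y]=0$ and $Yz=0$. So a function of $(z,I)$ has bounded $Y$ derivatives. Applying $Y$ to the coefficients of $\Delta_t$, however, costs a factor $t$. We therefore treat $\theta$ and $z$ as separate variables.

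For a function $F(t,\theta,z,I)$ with $(\theta,z)\in\T^2$, put $[F](t,\theta,I)=F(t,\theta,\theta-ty,I)$. Then
\begin{equation}\label{eq:chain}
\begin{gathered}
\rd_\theta[F]=[(\rd_\theta+\rd_z)F],\qquad\rd_I[F]=[(\rd_I-\sigma\rd_z)F],\\
\cT[F]=[\rd_tF+\Omega\rd_\theta F+(\Omega-y)\rd_zF].
\end{gathered}
\end{equation}
When $F$ is independent of $\theta$, the second formula is the identity $\sigma\rd_\theta=Y-\rd_I$ used in \cite{CL}. We call $F$ a \emph{profile} if it has zero mean in $z$ and vanishes at $I=0,L$ together with its derivatives of order at most $4$. We write $|F|_8$ for the $C^8$ norm in $(\theta,z,I)$.

\begin{lemma}\label{lem:damp}
Let $F$ be a profile and $\psi=\Delta_t^{-1}[F]$. Then
\[
\jap t^2|\rd_\theta\psi|+\jap t\big(|\rd_I\psi|+|\rd_\theta\rd_I\psi|\big)\ls|F|_8 .
\]
For $t\ge1$, the difference $\psi'=\psi-[\sigma^{-2}g^{-1}\rd_z^{-2}F]$ satisfies $t^3|\rd_\theta\psi'|+t^2|\rd_I\psi'|\ls|F|_8$.
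\end{lemma}
\begin{proof}
For $t\le1$ this is elliptic regularity. Let $t\ge1$. By \eqref{eq:chain},
\begin{equation}\label{eq:Lap}
\Delta_t[K]=[\sigma^2g\,\rd_z^2K+\mathcal LK],\qquad\mathcal L=t\mathcal L_1+\mathcal L_0,
\end{equation}
where $\mathcal L_0,\mathcal L_1$ are differential operators of order at most two. Their coefficients are independent of $z$ and bounded in $C^{10}$. Set
\[
K_0=\sigma^{-2}g^{-1}\rd_z^{-2}F,\qquad K_{j+1}=-\sigma^{-2}g^{-1}\rd_z^{-2}\mathcal LK_j\quad(j=0,1).
\]
Each $K_j$ has zero mean in $z$, vanishes at $I=0,L$, and satisfies $\|K_j\|_{C^{8-2j}}\ls t^{-2-j}|F|_8$. By \eqref{eq:Lap},
\[
\psi=[K_0+K_1+K_2]-\Delta_t^{-1}[\mathcal LK_2].
\]
The function $[\mathcal LK_2]$ is $O(t^{-3}|F|_8)$ in $C^0$ and $O(t^{-2}|F|_8)$ in $C^1$. By $W^{2,p}$ and Schauder estimates, its inverse Laplacian is $O(t^{-3}|F|_8)$ in $C^1$ and $O(t^{-2}|F|_8)$ in $C^2$. All the claims now follow from \eqref{eq:chain}.
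\end{proof}

\subsection{The approximate solution}
Let $\alpha_k(I)$ be the Fourier coefficients of $\omin\circ\Phi_0$, and let $\bar g(I)=Pg|_{t=0}$. Fix a smooth function $\vartheta(t)$ equal to $0$ for $t\le1$ and to $1$ for $t\ge2$. Define
\begin{align*}
a(t,z,I)&=\sum_{k\ne0}\alpha_k(I)\,e^{ikz}\exp\Big(-\tfrac13\nu t^3k^2(y')^2\bar g\Big),\\
\tilde a(t,\theta,z,I)&=\frac1\Omega\Big(\nu\sigma^2\,(\rd_\theta^{-1}g_{\ne})\,\rd_z^2a-\frac{\vartheta}{\sigma g}\,(\rd_z^{-2}a)\,\rd_za\Big).
\end{align*}
Both are profiles. For $\tilde a$ this uses $\int_\T A\,\rd_z^3A\ud z=0$ with $A=\rd_z^{-2}a$. We have $\tilde a(0)=0$ and $\rd_ta=\nu\sigma^2\bar g\,\rd_z^2a$. Differentiating the formulas, and absorbing powers of $\mu t$ into the exponential, gives
\begin{equation}\label{eq:a}
|a|_8+\mu^{-1}\big(|\rd_ta|_8+|\tilde a|_8\big)\ls\ep e^{-c\nu t^3},\qquad|\rd_t\tilde a|_8\ls\big(\ep\mu^2+\ep^2\jap t^{-2}\big)e^{-c\nu t^3}.
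\end{equation}
Our approximate solution is $G+W$, where $W=[a+\tilde a]$. Put $\psi_W=\Delta_t^{-1}W$. By \eqref{eq:a} and Lemma~\ref{lem:damp},
\begin{equation}\label{eq:W}
|W|+|\rd_\theta W|+\jap t^2|\rd_\theta\psi_W|+\jap t\big(|\rd_I\psi_W|+|\rd_\theta\rd_I\psi_W|\big)\ls\ep e^{-c\nu t^3}\ls\ep\rho .
\end{equation}

\begin{lemma}\label{lem:B}
The transverse gradient $B=\rd_I(G+W)$ satisfies $|B|\ls\ep\jap t$ and
\[
|B|+|\rd_\theta B|\ls\de(\mu+\rho),\qquad|\nabla B|\ls\de\mu^{-2}\gamma,\qquad|\cT B|\ls\de\gamma .
\]
It can be written as $B=B_0+\sum_{l\ne0}B_l(t,I)e^{ilz}+B'$, where $B_0=\rd_IG$ and
\[
|B_0|\ls\ep,\qquad\|B_l\|_{C^1}\ls\de\rho\,l^{-4},\qquad|B'|\ls\ep\rho .
\]
\end{lemma}
\begin{proof}
We have $\rd_IW=[F]$ with $F=(\rd_I-\sigma\rd_z)(a+\tilde a)$. Let $B_l$ be the Fourier coefficients of $-\sigma\rd_za$, and let $B'=[\rd_Ia+(\rd_I-\sigma\rd_z)\tilde a]$. All the bounds except that for $\cT B$ follow directly from \eqref{eq:G}, \eqref{eq:chain} and \eqref{eq:a}. For $\cT B$, note first that $|\cT B_0|\ls\ep\nu$. Next, $\rd_\theta F$ involves only $\tilde a$. Hence each of $\rd_tF$, $\Omega\rd_\theta F$ and $(\Omega-y)\rd_zF$ is $O(\ep\rho)$, by \eqref{eq:a}.
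\end{proof}

\begin{proposition}\label{prop:res}
The residual
\[
R=(\cT+b\cdot\nabla-\nu\Delta_t)(G+W)+\{\psi_W,G+W\}
\]
splits as $R=R_1+R_2$, with $\int_0^\infty\|R_1\|\ud t\ls\ep\mu$, $PR_2=0$ and $\|R_2\|\ls\ep\nu\lambda$.
\end{proposition}
\begin{proof}
The terms involving only $G$ are $\nu(P\Delta_*G-\Delta_tG)+b^I\rd_IG$. Their average in $\theta$ is $\nu P(\Delta_*-\Delta_t)G=O(\ep^2\nu\lambda)$, which we put in $R_1$. The rest is $O(\ep\nu\lambda)$ by \eqref{eq:b}, and we call it $R_2$.

Say that a term is \emph{negligible} if it is $O((\ep\mu^2+\ep^2\jap t^{-2})\rho)$. Such a term has norm $O(\ep\mu)$ in $L^1_tL^2$. It suffices to show that the remaining terms have a negligible sum.

The terms $b\cdot\nabla W$ and $\{\psi_W,G\}=-B_0\rd_\theta\psi_W$ are negligible by \eqref{eq:b}, \eqref{eq:W} and $|\rd_IW|\ls\de\rho$. By \eqref{eq:chain}, \eqref{eq:Lap} and \eqref{eq:a}, up to negligible terms,
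\[
(\cT-\nu\Delta_t)[a]=[\nu\sigma^2(\bar g-g)\rd_z^2a],\qquad(\cT-\nu\Delta_t)[\tilde a]=[\Omega\rd_\theta\tilde a].
\]
In the first expression we may replace $\bar g-g$ by $-g_{\ne}$, because $|\bar g-Pg|\ls\ep$.

It remains to treat $\{\psi_W,W\}$. By Lemma~\ref{lem:damp}, the parts containing $\tilde a$ are $O(\ep^2\mu\rho)$, hence negligible. The whole term is negligible for $t\le2$. For $t\ge1$, Lemma~\ref{lem:damp} lets us replace $\Delta_t^{-1}[a]$ by $[K_0]$, where $K_0=\sigma^{-2}g^{-1}\rd_z^{-2}a$. By \eqref{eq:chain},
\[
\{[K_0],[a]\}=[\rd_IK_0\,\rd_za-(\rd_\theta+\rd_z)K_0\,\rd_Ia]+[\sigma\,\rd_\theta K_0\,\rd_za],
\]
and the first bracket is negligible. So, up to negligible terms, what is left of $R$ is
\[
\Big[-\nu\sigma^2g_{\ne}\,\rd_z^2a+\Omega\rd_\theta\tilde a+\vartheta\sigma^{-1}\rd_\theta(g^{-1})\,(\rd_z^{-2}a)\,\rd_za\Big].
\]
This vanishes by the definition of $\tilde a$.
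\end{proof}

\section{Estimates for the error}

Let $r=w-G-W$. It vanishes on $\rd\cC$, and by \eqref{eq:w},
\begin{equation}\label{eq:r}
\cT r+V\cdot\nabla r-\nu\Delta_tr=-\{\psi_d+\Delta_t^{-1}r,G+W\}-R .
\end{equation}
Here $V$ is the divergence-free field given by $V\cdot\nabla=b\cdot\nabla+\{\psi_d+\psi_W+\Delta_t^{-1}r,\cdot\}$. Our aim is to show that $\|r(t)\|\ls\ep\mu$ for all $t$.

\subsection{Short times}
Put $t_0=\mu^{-1/2}$.

\begin{lemma}\label{lem:short}
For $t\le t_0$ we have $\|r(t)\|\ls\ep\mu$.
\end{lemma}
\begin{proof}
Initially $r(0)=P(\omin\circ\Phi_0-\omin\circ\Phi_*)=O(\ep^2)$. Test \eqref{eq:r} with $r$, and use \eqref{eq:psid} and $|\nabla(G+W)|\ls\ep\jap t$. This gives
\[
\tfrac{\mathrm d}{\mathrm dt}\|r\|\le C\ep\jap t(\|r\|+\ep^2)+\|R\|.
\]
Since $\ep t_0^2=\de$ and $\int_0^{t_0}\|R\|\ls\ep\mu$, Gr\"onwall's inequality applies.
\end{proof}

\subsection{The good unknown}
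The stream function
\[
\phi=\psi_d+\Delta_t^{-1}Pr
\]
is not damped by mixing. It contributes $B\rd_\theta\phi$ to the right side of \eqref{eq:r}, and this term is too large to be estimated directly. But $\phi$ varies slowly in time and $B$ is almost transported, so $B\rd_\theta\phi$ is almost equal to $\cT(\phi B/\Omega)$. We therefore define
\[
\xi=\frac{\phi B}\Omega,\qquad h=r-\xi,\qquad\psi_h=\Delta_t^{-1}h_{\ne},\qquad\psi_\xi=\Delta_t^{-1}\xi_{\ne},\qquad N=\|h\|+\ep^2\lambda .
\]
Both $\xi$ and $h$ vanish on $\rd\cC$, and $\psi_d+\Delta_t^{-1}r=\phi+\psi_h+\psi_\xi$.

\begin{lemma}\label{lem:xi}
We have $\|h\|\ls\|r\|+\ep^2$ and $\|r\|+\|\phi\|_{C^1}\ls N$. Moreover,
\begin{gather*}
|\xi|+|\rd_\theta\xi|\ls\de(\mu+\rho)N,\qquad|\nabla\xi|\ls\de\mu^{-2}\gamma N,\\
\|\psi_\xi\|_{C^1}\ls\de N,\qquad\|\psi_\xi\|_{H^1}\ls\ep N .
\end{gather*}
\end{lemma}
\begin{proof}
By \eqref{eq:psid} and Lemma~\ref{lem:ell}, $\|\phi\|_{C^1}\ls\ep^2\lambda+\|r\|$. Hence $\|\xi\|\ls\de(\ep^2\lambda+\|r\|)$, which gives the first two claims for small $\de$. The bounds on $\xi$ then follow from Lemma~\ref{lem:B}, and $\|\psi_\xi\|_{C^1}\ls\|\xi\|_{L^\infty}$. Finally,
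\[
\xi=\rd_I\big((G+W)\phi/\Omega\big)-(G+W)\,\rd_I(\phi/\Omega),
\]
so $\|\xi\|_{H^{-1}}\ls\ep N$.
\end{proof}

\subsection{The multiplier}
Let $\zeta(I)\in[0,1]$ be a smooth cutoff that vanishes near $0$ and $L$, equals $1$ on $[\mu,L-\mu]$, and satisfies $|\zeta'|\ls\mu^{-1}$. Define $J:L^2(\cC)\to L^2(\T\times\R)$ by
\[
(Jf)(\theta,y(I))=\zeta(I)\,|y'(I)|^{-1/2}f(\theta,I),
\]
extended by zero. Then $J^*J=\zeta^2$, and $J$ commutes with $\rd_\theta$, $y\rd_\theta$ and $e^{ilz}$. For $f\in H^1_0$, the $L^2$ norm of $f$ on the layer $\Lambda=\{I\notin[\mu,L-\mu]\}$ is at most $\mu\|\rd_If\|$. Consequently
\begin{equation}\label{eq:J}
\|Jf\|_{H^1}\ls\|\nabla f\|,\qquad\|(1-\zeta^2)f\|\ls\mu\|\nabla f\|\qquad(f\in H^1_0).
\end{equation}

Let $(k,\eta)$ be the variables dual to $(\theta,y)$ under the unitary Fourier transform. The field $Y/y'$ has symbol $i(\eta+kt)$. For $k\ne0$ put
\[
m(k,\eta)=\frac1k\arctan\frac\eta{|k|},\qquad\tilde m(k,\eta)=\frac1k\arctan(\mu\eta),\qquad d(k,\eta)=\frac{|k|}{k^2+\eta^2},
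\]
and set all three equal to $0$ for $k=0$. With $p_0=1$ and $p_l=\rho\,l^{-4}$ for $l\neq0$, define
\begin{align*}
M(t,k,\eta)&=\tilde m(k,\eta)+\sum_{l\in\Z}p_l\,m(k+l,\eta-lt),\\
\cK(t)&=\sum_k\int_\R\Big(\frac{\mu\,\mathbf 1_{k\ne0}}{1+\mu^2\eta^2}+\sum_{l\in\Z}p_l\,d(k+l,\eta-lt)\Big)|\widehat{Jh}|^2\ud\eta .
\end{align*}
The symbol $M$ is real and even in $(k,\eta)$. It satisfies $|M|\ls\jap k^{-1}$ and $|M(t,0,\eta)|\ls\rho$. Put $v=J^*MJh$, a real function in $H^1_0$.

The operator $\rd_t+y\rd_\theta$ acts as $\rd_t-k\rd_\eta$ on Fourier transforms. We have $k\rd_\eta\tilde m=\mu\mathbf 1_{k\neq0}/(1+\mu^2\eta^2)$ and
\[
(k\rd_\eta-\rd_t)\,m(k+l,\eta-lt)=d(k+l,\eta-lt).
\]
Integrating by parts in $\eta$, we obtain
\begin{equation}\label{eq:comm}
\frac{\mathrm d}{\mathrm dt}\jap{h,v}+\cK=2\jap{(\rd_t+y\rd_\theta)h,v}+O(\mu\rho\|h\|^2).
\end{equation}
The last term comes from differentiating $p_l$.

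Fix $T\ge t_0$. Until the end of this section, time norms are taken over $[t_0,T]$. Set
\[
E^2=\sup_t\|h\|^2+\nu\int\|\nabla h\|^2\ud t,\qquad X^2=E^2+\int\cK\ud t .
\]

\begin{lemma}\label{lem:X}
For both $f=h$ and $f=v$,
\begin{equation}\label{eq:X}
\sup_t\|f\|^2+\int\Big(\nu\|\nabla f\|^2+\mu\|f_{\ne}\|^2+\sum_{l\in\Z}p_l\|e^{ilz}f\|_\star^2\Big)\ud t\ls X^2 .
\end{equation}
In addition, $\|\rd_\theta v\|\ls\|h_{\ne}\|$ and $\mu\int\|v\|^2\ud t\ls X^2$.
\end{lemma}
\begin{proof}
Since $\mu\le\mu/(1+\mu^2\eta^2)+\nu\eta^2$, \eqref{eq:J} gives $\mu\|h_{\ne}\|^2\ls\cK+\nu\|\nabla h\|^2$. The bounds on $M$ give
\begin{gather*}
\|\rd_\theta v\|\ls\|h_{\ne}\|,\qquad\|v\|\ls\|MJh\|\ls\|h_{\ne}\|+\rho\|h\|,\\
\|\nabla v\|\ls\|\nabla h\|+\mu^{-1}\|MJh\| .
\end{gather*}
These prove everything except the bound on the sum over $l$.

By \eqref{eq:J} and duality, $J^*$ is bounded from $H^{-1}(\T\times\R)$ to $H^{-1}$. Multiplication by $e^{ilz}$ moves the frequency $(k,\eta)$ to $(k+l,\eta-lt)$. Thus
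\[
\|e^{ilz}J^*F\|_\star^2\ls\sum_k\int d(k+l,\eta-lt)\,|\widehat F|^2\ud\eta .
\]
Taking $F=MJh$ and $F=Jh$ settles the cases of $v$ and of $\zeta^2h$.

It remains to treat $(1-\zeta^2)h$. For $\varphi\in H_0^1$, the bounds $\|\varphi_k\|_{L^2(\Lambda)}\le\mu\|\rd_I\varphi_k\|$ and $\|\varphi_k\|_{L^2(\Lambda)}\le\|\varphi_k\|$ on its Fourier coefficients give $\||\rd_\theta|^{1/2}\varphi\|_{L^2(\Lambda)}\ls\mu^{1/2}\|\nabla\varphi\|$. By duality and \eqref{eq:J},
\[
\|e^{ilz}(1-\zeta^2)h\|_\star\ls\mu^{1/2}\|(1-\zeta^2)h\|\ls\nu^{1/2}\|\nabla h\| .
\]
Since $\sum_lp_l\ls1$, this completes the proof.
\end{proof}

\subsection{The equation for the good unknown}
Put $\kappa=\de^{1/2}$ and make the bootstrap assumption
\begin{equation}\label{eq:boot}
X\le\kappa\mu^2 .
\end{equation}
Then $N\ls\kappa\mu^2$. Split $V=V_1+V_2+V_3$, where
\begin{gather*}
V_1\cdot\nabla=b\cdot\nabla+\{\phi+\psi_\xi,\cdot\}-\rd_\theta\psi_W\,\rd_I,\\
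V_2\cdot\nabla=\rd_I\psi_W\,\rd_\theta,\qquad V_3\cdot\nabla=\{\psi_h,\cdot\}.
\end{gather*}
For $t\ge t_0$, \eqref{eq:W} gives $|\rd_\theta\psi_W|\ls\ep t_0^{-2}=\de\mu^2$. Together with \eqref{eq:b}, Lemma~\ref{lem:xi}, \eqref{eq:Linf} and \eqref{eq:X}, this yields
\begin{equation}\label{eq:V}
|V_1|\ls\kappa\mu^2,\qquad|V_2|+|\rd_\theta V_2|\ls\de\mu\rho,\qquad\|V_3\|_{L^2_tL^\infty}\ls\mu^{-1/2}X\le\kappa\nu^{1/2}.
\end{equation}

We measure source terms in the norm
\[
\|S\|_{\cS}=\inf\Big(\|S_1\|_{L^1_tL^2}+\mu^{-1/2}\|S_2\|_{L^2_tL^2}+\nu^{-1/2}\|S_3\|_{L^2_tH^{-1}}\Big),
\]
where the infimum is over all splittings $S=S_1+S_2+S_3$ with $PS_2=0$. By \eqref{eq:X},
\begin{equation}\label{eq:dual}
\int\big(|\jap{S,h}|+|\jap{S,v}|\big)\ud t\ls\|S\|_\cS X .
\end{equation}

\begin{proposition}\label{prop:eqh}
Under \eqref{eq:boot}, we have
\begin{equation}\label{eq:h}
\cT h+V\cdot\nabla h-\nu\Delta_th=\sum_{l\ne0}B_le^{ilz}\rd_\theta\psi_h+S,\qquad\|S\|_\cS\ls\ep\mu+\kappa X .
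\end{equation}
\end{proposition}
\begin{proof}
We have $\cT\xi=B\rd_\theta\phi+(B/\Omega)\rd_t\phi+\phi\,\cT(B/\Omega)$. Subtracting this from \eqref{eq:r} gives the equation in \eqref{eq:h}, with
\begin{align*}
S={}&-R+B_0\rd_\theta(\psi_h+\psi_\xi)+\nu\Delta_t\xi-V_3\cdot\nabla\xi-(B/\Omega)\rd_t\phi+S',\\
S'={}&B'\rd_\theta\psi_h+(B-B_0)\rd_\theta\psi_\xi-\rd_I(\phi+\psi_h+\psi_\xi)\rd_\theta W\\
&-\phi\,\cT(B/\Omega)-(V_1+V_2)\cdot\nabla\xi .
\end{align*}
Let $X'=X+\ep^2$. By Poincar\'e's inequality, $\sup_tN+\|\gamma^{1/2}N\|_{L^2_t}\ls X'$. Also,
\begin{equation}\label{eq:gamma}
\|f(t)\|\le\gamma(t)N(t)\ \text{ for all }t\quad\Longrightarrow\quad\|f\|_\cS\ls X' .
\end{equation}
To see this, take $S_1=(\mu\rho/\gamma)f$ and $S_3=(\nu/\gamma)f$. We now go through the terms of $S$.

\emph{The residual.} Proposition~\ref{prop:res} gives $\|R\|_\cS\ls\ep\mu+\mu^{-1/2}\ep\nu^{1/2}\ls\ep\mu$.

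\emph{The term with $B_0$.} It has zero mean in $\theta$, and its $L^2$ norm is $\ls\ep\|h_{\ne}\|+\ep^2N$. As a term of type $S_2$, it contributes $\ls\de X+\de^2\nu^{1/2}\|N\|_{L^2_t}\ls\de X'$.

\emph{The terms $\nu\Delta_t\xi$ and $V_3\cdot\nabla\xi$.} These are of type $S_3$. By Lemma~\ref{lem:xi}, $\nu\|\nabla\xi\|^2\ls\de^2\gamma N^2$, so the first contributes $\ls\de X'$. The second equals $\operatorname{div}(V_3\xi)$ and contributes $\ls\kappa X'$ by \eqref{eq:V}.

\emph{The term $S'$.} By \eqref{eq:W}, \eqref{eq:V} and Lemmas~\ref{lem:B} and~\ref{lem:xi}, each of its summands has $L^2$ norm $\ls\de\gamma N$. Here we use $|B-B_0|\ls\de\rho$ and $\|\psi_\xi\|_{H^1}\ls\ep N$ for the second summand, and the bound on $\rd_\theta\xi$ for $V_2\cdot\nabla\xi$. So \eqref{eq:gamma} gives $\|S'\|_\cS\ls\de X'$.

\emph{The term with $\rd_t\phi$.} Average \eqref{eq:r} in $\theta$. Since $P\{\psi,G+W\}=-\rd_IP(W\rd_\theta\psi)$ for any $\psi$, we find
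\[
\rd_tPr=\nu P\Delta_tr-\rd_IP\big((V_1^I+V_3^I)r\big)+\rd_IP\big(W\rd_\theta(\phi+\psi_h+\psi_\xi)\big)-PR_1 .
\]
The operator $\Delta_tP\Delta_t^{-1}$ is bounded on $L^2$, so $\|\Delta_t^{-1}P\Delta_tr\|\ls\|r\|$ by duality. The time derivative of $\Delta_t^{-1}$ has norm $O(\ep\nu)$ on $L^2$. With \eqref{eq:psid}, \eqref{eq:W} and \eqref{eq:V}, we conclude that
\[
\|\rd_t\phi\|\ls\big(\mu^2+\mu\rho+\|V_3\|_{L^\infty}\big)N+\|R_1\| .
\]
Multiplying by $|B|\ls\de(\mu+\rho)$ gives
\[
\|(B/\Omega)\rd_t\phi\|\ls\de\gamma N+\de\|V_3\|_{L^\infty}N+\de\|R_1\|.
\]
Split the function accordingly into three parts. The first is covered by \eqref{eq:gamma}, the second is of type $S_3$ by \eqref{eq:V}, and the third is of type $S_1$. The total is $\ls\de X'+\ep\mu$.

Adding the contributions, and using $\ep^2\le\ep\mu$, proves the proposition.
\end{proof}

\subsection{Closing the bootstrap}

\begin{proposition}\label{prop:close}
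We have $X\ls\ep\mu$ for every $T\ge t_0$, and $\|r(t)\|\ls\ep\mu$ for every $t\ge0$.
\end{proposition}
\begin{proof}
Assume \eqref{eq:boot}. We first bound the sum in \eqref{eq:h}. For $f=h$ or $f=v$, move half a $\theta$ derivative to the other factor and use \eqref{eq:half} and Lemma~\ref{lem:B}:
\[
|\jap{B_le^{ilz}\rd_\theta\psi_h,f}|\ls\||\rd_\theta|^{1/2}(B_l\psi_h)\|_{H^1}\|e^{-ilz}f\|_\star\ls\de\,p_l\,\|h\|_\star\|e^{-ilz}f\|_\star .
\]
Sum over $l\neq0$ and integrate in time. By the Cauchy--Schwarz inequality and \eqref{eq:X}, the result is $\ls\de X^2$. With \eqref{eq:dual}, the whole right side of \eqref{eq:h}, tested against $h$ or $v$, contributes $\ls\ep\mu X+\kappa X^2$.

Test \eqref{eq:h} with $h$. The transport terms drop out, and $\|h(t_0)\|\ls\ep\mu$ by Lemmas~\ref{lem:short} and~\ref{lem:xi}. Hence
\begin{equation}\label{eq:E}
E^2\ls(\ep\mu)^2+\ep\mu X+\kappa X^2 .
\end{equation}

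Next insert \eqref{eq:h} into \eqref{eq:comm}. By \eqref{eq:V} and Lemma~\ref{lem:X}, the remaining terms obey
\begin{align*}
\int|\jap{(\Omega-y)\rd_\theta h,v}|\ud t&\ls\ep\int\|h_{\ne}\|\,\|\rd_\theta v\|\ud t\ls\de X^2,\\
\int|\jap{\nu\Delta_th,v}|\ud t&\ls\nu\|\nabla h\|_{L^2_tL^2}\|\nabla v\|_{L^2_tL^2}\ls EX,\\
\int|\jap{V_1\cdot\nabla h,v}|\ud t&\ls\kappa\mu^2\,\|\nabla h\|_{L^2_tL^2}\|v\|_{L^2_tL^2}\ls\kappa X^2,\\
\int|\jap{V_2\cdot\nabla h,v}|\ud t&\ls\de\int\mu\rho\,\|h\|\big(\|v\|+\|\rd_\theta v\|\big)\ud t\ls\de X^2,\\
\int|\jap{V_3\cdot\nabla h,v}|\ud t&\ls\|V_3\|_{L^2_tL^\infty}\,E\,\|\nabla v\|_{L^2_tL^2}\ls\kappa X^2 .
\end{align*}
Also $|\jap{h,v}|\ls E^2$ and $\int\mu\rho\|h\|^2\ud t\le E^2$. Therefore
\[
X^2\ls E^2+EX+\ep\mu X+\kappa X^2 .
\]
By Young's inequality and \eqref{eq:E}, this gives $X\le C\ep\mu=C\kappa\cdot\kappa\mu^2$ when $\de_0$ is small. Decreasing $\de_0$ further, we improve \eqref{eq:boot} by a factor $2$.

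The quantity $X$ is continuous in $T$, and \eqref{eq:boot} holds strictly at $T=t_0$. So the bound holds for all $T$. The estimate for $r$ follows from Lemmas~\ref{lem:short} and~\ref{lem:xi}.
\end{proof}

\section{Decay for $\om$ and $u$}

One more lemma is needed to return to the streamlines of $u_*$.

\begin{lemma}\label{lem:return}
For $f\in H^1(D)$ and $\tau\ge0$, we have $\|f-\PP f\|\le\|(f\circ\Phi_\tau)_{\ne}\|+C\ep\|\nabla f\|$.
\end{lemma}
\begin{proof}
The maps $\Phi_{\tau'}$ preserve area and tend to $\Phi_*$ as $\tau'\to\infty$. Hence
\[
\|f\circ\Phi_*-f\circ\Phi_\tau\|\le\|\nabla f\|\int_\tau^\infty\|\rd_{\tau'}\Phi_{\tau'}\|_{L^\infty}\ud\tau'\ls\ep\|\nabla f\| .
\]
Since $\|f-\PP f\|=\|(f\circ\Phi_*)_{\neq}\|$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement about convex holes is Lemma~\ref{lem:twist}. We have
\[
(\om-\bar\om)\circ\Phi_{\nu t}=(G-\bar\om\circ\Phi_{\nu t})+W+r .
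\]
So \eqref{eq:m1} follows from \eqref{eq:psid}, \eqref{eq:W} and Proposition~\ref{prop:close}.

In the moving variables, the stream function of $u-\bar u$ is
\[
(q-1)\,\chi\circ\Phi_{\nu t}+\psi_d+\Delta_t^{-1}r+\psi_W .
\]
The first three terms are $O(\ep\mu)$ in $H^1$. Thus \eqref{eq:W} gives \eqref{eq:m2}. It also gives \eqref{eq:m3}, because $|\{\psi_W,\chi\circ\Phi_{\nu t}\}|\ls\ep|\rd_I\psi_W|+|\rd_\theta\psi_W|$.

For \eqref{eq:m4}, apply Lemma~\ref{lem:return} to $\om$. By Lemma~\ref{lem:flux}, $\mu\ep^2\int_0^\infty\|\nabla\om\|^2\ls\de^2\ep^2$. It remains to consider $w_{\ne}=W_{\ne}+r_{\ne}$. The contribution of $W$ is $\ls\ep^2$ by \eqref{eq:W}, and that of $r$ on $[0,t_0]$ is $\ls\ep^2$ by Lemma~\ref{lem:short}. Finally, Lemmas~\ref{lem:xi} and~\ref{lem:X} and Proposition~\ref{prop:close} give
\[
\mu\int_{t_0}^\infty\|r_{\ne}\|^2\ud t\ls\int_{t_0}^\infty\big(\mu\|h_{\ne}\|^2+\gamma N^2\big)\ud t\ls(\ep\mu)^2 .\qedhere
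\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:floor}]
Let $\|\cdot\|_{\rm av}$ be the root mean square of the $L^2$ norm over $t\in[1/\nu,2/\nu]$. On this interval $\rho\ls\mu^{10}$. By \eqref{eq:W}, Lemmas~\ref{lem:B}, \ref{lem:xi} and~\ref{lem:X}, and Proposition~\ref{prop:close},
\[
\|(W+r)_{\ne}\|_{\rm av}\ls\ep\mu^2,\qquad\|\nabla(W+r)\|_{\rm av}\ls\ep\mu .
\]
Put $\om_s=G\circ\Phi_{\nu t}^{-1}$. Lemma~\ref{lem:return} and $\ep\ge\mu^{3/2}$ give
\begin{equation}\label{eq:av}
\|(1-\PP)(\om-\om_s)\|_{\rm av}\ls\ep\mu^2\le\mu^{1/2}\ep^2 .
\end{equation}

Let $\bar\psi=\Delta^{-1}\bar\om$. The function $\om_s$ is constant on the level sets of $\chi+\bar\psi$, and $\om_s=\bar\om+O(\ep^2)$ in $C^1$ by \eqref{eq:psid}. Hence $\{\chi,\om_s\}=-\{\bar\psi,\bar\om\}+O(\ep^3)$. In the starred variables this reads $\Omega_*\rd_\theta\om_s=\rd_IG\,\rd_\theta\bar\psi+O(\ep^3)$. Integrating in $\theta$,
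\[
(1-\PP)\om_s=\Omega_*^{-1}\,\rd_IG\,(1-\PP)\bar\psi+O(\ep^3)=:\ep^2\,\Xi(\nu t)+O(\ep^3).
\]
The function $\Xi(\tau)$ is continuous in $\tau$ and independent of $\ep$ and $\nu$. In view of \eqref{eq:av}, it suffices to show that $\Xi(1)\ne0$.

Since $\PP f\neq0$, the eigenfunction expansion shows that $G(1,\cdot)\not\equiv0$. As $G(1,\cdot)$ vanishes at the endpoints, there is an interval on which both $G(1,\cdot)$ and $\rd_IG(1,\cdot)$ are nonzero. Suppose that $\Xi(1)=0$. On the corresponding band of streamlines we then have $\bar\psi(1)=\Theta(\chi)$ for some function $\Theta$, and so
\[
\Theta''(\chi)|\nabla\chi|^2=\bar\om(1)\ne0 .
\]
Thus $|\nabla\chi|$ is constant on each streamline of the band. In the notation of Lemma~\ref{lem:twist}, the harmonic function $\log|Z'|$ is radial on a subannulus. It follows that $\varsigma Z''/Z'$ is constant, so $Z=Z_0+Z_n\varsigma^n$ for a single $n$. Injectivity forces $n=\pm1$. Then $D$ is bounded by concentric circles, contrary to the hypothesis.
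\end{proof}

\end{document}
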